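# Heights along Zariski dense orbits grow at least polynomially

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a rational self-map $f$ of a variety $X$ of dimension at least two, defined over $\overline{\mathbb Q}$. Assume that the orbit $(x_n)$ of a point is well defined and Zariski dense. We prove that, for $N$ large, any $N$ consecutive points of this orbit include one of logarithmic height at least $N^c$. The exponent $c>0$ depends only on the dimension of a projective space containing $X$. This replaces the logarithm in the height gap theorem of Bell, Hu and Satriano by a power, with no hypothesis on the indeterminacy locus or the dynamical degrees of $f$. We deduce a dichotomy for the solutions of rational difference equations, and the Kawaguchi–Silverman conjecture for families of endomorphisms of projective space over a translation of the line.

**Contents**

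1. Introduction
2. Heights, degrees and determinants
3. Points of small height on varieties of large degree
4. Dense orbits and the graphs of the iterates
5. From a proper subvariety to a smaller one
6. The first proper subvariety
7. The polynomial lower bound
8. Difference equations and arithmetic degrees

## 1. Introduction

In [BGS 21], Bell, Ghioca and Satriano asked how slowly heights can grow along an orbit $x_n=f^n(x_0)$ of a rational map defined over $\overline{\mathbb Q}$. Their question extended work of Bell, Nguyen and Zannier [BNZ 20] on the coefficients of $D$-finite series. Bell, Hu and Satriano [BHS 20] proved that if a rational function $g$ takes infinitely many values on the orbit, then
$$\limsup_{n\to\infty}\frac{h(g(x_n))}{\log n}>0 .$$
They also obtained a logarithmic lower bound outside a set of indices of density zero.

The translation $t\mapsto t+1$ shows that the logarithm cannot be improved for orbits lying on curves. Our aim is to show that it can be improved for all other infinite orbits. If the orbit is Zariski dense in a variety $X\subset\mathbb P^r$ of dimension at least two, then
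$$\max_{n_0\le n<n_0+N}h(x_n)\ \ge\ N^{c}$$
for every $n_0$ and all large $N$, with $c=c(r)>0$ (see Theorem 7.2). The underlying estimate is uniform: it involves the degrees of $X$ and $f$, but not the heights of their coefficients (see Theorem 7.1).

A power of $N$ is the correct scale, as the map $(t,z)\mapsto(t+1,2z)$ shows. We do not determine the best exponent. Our bound concerns the maximal height of a point in each window, so it does not contain the statements of [BHS 20] about a single function $g$ or about almost all indices.

Exponential growth is known for generic orbits under hypotheses on the dynamical degrees, notably cohomological hyperbolicity (see Matsuzawa and Wang [MW 24]). For étale endomorphisms, one may use the $p$-adic parametrization of orbits of Bell, Ghioca and Tucker [BGT 10]. Neither tool applies to an arbitrary rational map, whose orbit may meet the indeterminacy locus modulo every prime. To our knowledge, no polynomial bound has been published in this generality.

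As an application, we consider the equations $z_{n+1}=F_n(z_n)$, where $F_t$ is an endomorphism of degree $\delta\geq2$ of a projective space, depending rationally on $t$. Either $h(z_n)$ grows like $\delta^n$, or $z_n$ is eventually a rational function of $n$ on arithmetic progressions (see Theorem 8.4). This proves the Kawaguchi–Silverman conjecture [KS 16] for the maps $(t,z)\mapsto(t+1,F_t(z))$. It also describes the solutions excluded by the admissibility hypothesis in Halburd's theorem on first order equations [Ha 05].

The proof traps many points of a long orbit segment of small height in smaller and smaller subvarieties $Z$. At each stage we examine the degrees of the graphs of the iterates of $f$ on $Z$. If these degrees become large, the determinant method applies. If they stay small and $Z\neq X$, Bézout's inequality is enough. If they stay small and $Z=X$, we find a prime at which the orbit can be followed $p$-adically.

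The paper is organized as follows. Section 2 collects elementary estimates, and Section 3 contains the form of the determinant method which we need. In Section 4 we introduce the graphs of the iterates. The descent is carried out for proper subvarieties in Section 5 and for $X$ in Section 6. The main theorems are proved in Section 7 and applied in Section 8.

## 2. Heights, degrees and determinants

In this section we fix notation and recall standard inequalities. We also explain how to write down a rational map whose graph has small degree (see Lemma 2.5).

Varieties are taken over $\overline{\mathbb Q}$, and $K$ denotes a number field. A **prime** is a nonzero prime ideal of its ring of integers. For $a\in K^s$, we denote by $h(a)$ the absolute logarithmic Weil height of $[1:a_1:\dots:a_s]$. The height of a polynomial is that of its vector of coefficients. We set $\kappa:=[K:\mathbb Q]/\log2$.

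**Lemma 2.1.**

1. *One has $h(a)\le h(a,b)\le h(a)+h(b)$. Any vector of monomials of degree $\le e$ in $a$ has height $\le e\,h(a)$. If $P$ has degree $\le e$ and at most $D$ terms, then $h(P(a))\le h(P)+e\,h(a)+\log D$.*
2. *A vector $a$ fails to be integral at no more than $\kappa h(a)$ primes. If $\alpha\in K^*$, then $h(1/\alpha)=h(\alpha)$ and $\operatorname{ord}_{\mathfrak p}\alpha\le\kappa h(\alpha)$ for every prime $\mathfrak p$.*
3. *Consider a matrix over $K$ with $D$ columns, whose rows have height $\le B$. Its minors of size $D$ have height $\le D(B+\log D)$. If its rank is less than $D$, then its kernel contains a nonzero vector of $K^D$ of height $\le D(B+\log D)$.*

*Proof.* Apply the triangle inequality at each place, and the product formula. For the last assertion, Cramer's rule gives a vector of the kernel whose nonzero entries are, up to sign, minors of one fixed set of fewer than $D$ rows. ∎

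The **degree** of a closed subset of $\mathbb A^s$ is the sum of the degrees of all its irreducible components. In particular, it bounds their number.

**Definition 2.2.** A **formula of degree $\le e$** is a tuple $\Phi=(Q,P_1,\dots,P_t)$ of polynomials of degree $\le e$, regarded as the map $(P_1/Q,\dots,P_t/Q)$. It is **defined at** $a$ if $Q(a)\ne0$.

**Lemma 2.3.**

1. *For closed subsets $Y,Y'\subset\mathbb A^s$, one has $\deg(Y\cap Y')\le\deg Y\cdot\deg Y'$.*
2. *Let $W$ be irreducible of dimension $j$. If a formula of degree $\le e$, with $e\geq1$, is defined at some point of $W$, then the closure of the image of $W$ has degree $\le e^j\deg W$.*

*Proof.* The first assertion is Bézout's inequality (see [He 83]). For the second, let $j'\le j$ be the dimension of the image, and pull back $j'$ general hyperplanes. Their intersection with $W$ has at most $e^{j'}\deg W$ components. Each point of the corresponding section of the image is the image of one of these components. ∎

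**Lemma 2.4.** *Let $\mathcal O$ be a complete discrete valuation ring with uniformizer $\pi$. Let $w_i\in\pi^{o_i}\mathcal O^D$, where $0\le o_0\le o_1\le\cdots$. If the rows of a square matrix of size $D$ are finite or convergent $\mathcal O$-linear combinations of the $w_i$, then its determinant has order at least $o_0+\dots+o_{D-1}$.*

*Proof.* Expand the determinant by multilinearity. Only the terms involving $D$ distinct indices survive. ∎

The next lemma uses Kronecker's classical device of differentiating a norm.

**Lemma 2.5.** *Let $X\subset\mathbb A^r$ be irreducible and let $\varphi:X\dashrightarrow\mathbb A^r$ be a rational map. If the closure $\Gamma$ of its graph has degree $\le\Delta$, then $\varphi$ is given by a formula of degree $\le r2^{r+1}\Delta$.*

*Proof.* Set $m=\dim X$. Choose coordinates $u=(u_1,\dots,u_m)$ which are algebraically independent on $X$, and a linear form $w$ generating $\overline{\mathbb Q}(X)$ over $\overline{\mathbb Q}(u)$. Let $g$ be a coordinate of $\varphi$.

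The closure of the image of $\Gamma\times\mathbb A^1_\lambda$ under $(u,\lambda,w+\lambda g)$ is a hypersurface of $\mathbb A^{m+2}$. By Lemma 2.3, its irreducible equation $R(u,\lambda,T)$ has degree $\le2^{m+1}\Delta$. By Gauss's lemma,
$$R=a(u)\prod_\sigma\bigl(T-\sigma(w)-\lambda\sigma(g)\bigr),\qquad a(u)\neq0,$$
where $\sigma$ runs over the embeddings of $\overline{\mathbb Q}(X)$ over $\overline{\mathbb Q}(u)$. Differentiating $R(u,\lambda,w+\lambda g)=0$ at $\lambda=0$ gives
$$R_\lambda(u,0,w)+g\,R_T(u,0,w)=0.$$
The conjugates of $w$ are distinct, so $R_T(u,0,w)$ is not identically zero on $X$. This expresses $g$ as a fraction. It remains to take a common denominator for the $r$ coordinates. ∎

## 3. Points of small height on varieties of large degree

In this section we show that the points of small height on a variety of large degree lie on a hypersurface section of controlled degree. No bound on the height of the variety is assumed.

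**Proposition 3.1.** *Let $s\geq1$. There exist $C_0=C_0(s)$ and $H_0=H_0(K,s)\geq2$ with the following property. Let $H\ge H_0$, and let $W\subset\mathbb A^s$ be irreducible, of positive dimension and of degree $\delta\ge H^{3s^2}$. Then some polynomial of degree $\le\delta^{C_0}$, not identically zero on $W$, vanishes at all the points of $W\cap K^s$ of height $\le H$.*

*Proof.* The exponents written $O(1)$ in this proof depend only on $s$. Set $j=\dim W$. As $\delta>1$, we have $j<s$.

• **Reduction to a hypersurface.** We may assume that $z_1,\dots,z_j$ are algebraically independent on $W$. For $i>j$, let $P_i(z_1,\dots,z_j,z_i)$ be the irreducible equation of the projection of $W$. By Lemma 2.3, $\deg P_i\le\delta$.

Consider an irreducible subvariety of $\bigcap_i\{P_i=0\}$ containing $W$. On it, $z_1,\dots,z_j$ are algebraically independent and the other coordinates are algebraic over them. Thus it equals $W$. By Bézout's inequality, $\delta\le\prod_i\deg P_i$. So one of these polynomials, which we call $P$, has degree $\delta_0$ with
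$$H^{3s}\le\delta_0\le\delta.$$
Let $\Sigma$ be the set of zeros of $P$ in $K^{j+1}$ of height $\le H$. It is enough to find a polynomial of degree $\le\delta^{O(1)}$ which vanishes on $\Sigma$ and is not divisible by $P$.

• **The height of $P$.** We are done if some polynomial of degree $\le\delta_0$, not proportional to $P$, vanishes on $\Sigma$. Otherwise $P$ spans the kernel of the evaluation map on $\Sigma$ in degree $\le\delta_0$. By Lemma 2.1(3), we may then scale $P$ so that it has coefficients in $K$ and height $\le\delta^{O(1)}$.

The singular points of $\{P=0\}$ are zeros of a nonzero partial derivative of $P$. Let $\Sigma'$ be the set of the other points of $\Sigma$.

• **Partition of $\Sigma'$.** For $a\in\Sigma'$, choose $i$ with $\partial_iP(a)\ne0$. By Lemma 2.1, the point $a$, the coefficients of $P$ and the number $1/\partial_iP(a)$ are all integral outside a set of at most $B$ primes. Here $B\le\delta^{O(1)}$ is an integer independent of $a$.

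Choose a prime $\mathfrak p$ outside that set, among the $B+1$ primes of smallest norm. By the prime ideal theorem, its norm is $\le\delta^{O(1)}$ if $H_0$ is large. The data $(i,\mathfrak p,a\bmod\mathfrak p)$ divide $\Sigma'$ into at most $\delta^{O(1)}$ classes.

• **Each class lies on a hypersurface of degree less than $\delta_0$.** Set $e=\lceil H^{2j}\rceil<\delta_0$ and $D=\binom{e+j+1}{j+1}$. Denote by $v(a)\in K^D$ the vector of all monomials of degree $\le e$ in $a$.

Fix a class and a point $a$ in it. Let $\mathcal O$ be the completed local ring at $\mathfrak p$, with uniformizer $\pi$. For $a'$ in the class, let $t\in\pi\mathcal O^j$ consist of the coordinates of $a'-a$ other than the $i$-th. By Hensel's lemma, $a'_i$ is the value at $t$ of a fixed power series over $\mathcal O$. Therefore
$$v(a')=\sum_{\alpha\in\mathbb N^j}(t/\pi)^\alpha\,\pi^{|\alpha|}c_\alpha,$$
with $c_\alpha\in\mathcal O^D$ independent of $a'$.

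At most $o^j$ multi-indices satisfy $|\alpha|<o$. By Lemma 2.4, the determinant of any $D$ vectors $v(a')$ has order at least $\frac D2\lfloor(D/2)^{1/j}\rfloor$. If such a determinant is nonzero, Lemma 2.1 gives
$$\tfrac12\lfloor(D/2)^{1/j}\rfloor\le\kappa(eH+\log D).$$
The left-hand side is at least a constant multiple of $e^{1+1/j}\ge eH^2$. So this inequality fails if $H_0$ is large. Hence the vectors $v(a')$ do not span $K^D$, and a nonzero polynomial of degree $\le e$ vanishes on the class.

Multiply these polynomials together, and by a nonzero partial derivative of $P$. Every factor has degree less than $\delta_0$, so the irreducible polynomial $P$ does not divide the product. ∎

**Remark 3.2.** This is the determinant method of Bombieri and Pila [BP 89], in the $p$-adic form due to Heath-Brown [HB 02]. Much sharper estimates with polynomial dependence on the degree are given in [CCDN 20]. The idea of first forcing the degree to be large and then descending through subvarieties was used by Ellenberg, Lawrence and Venkatesh [ELV 23]. They raise the degree by étale covers, whereas we use graphs of iterates.

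## 4. Dense orbits and the graphs of the iterates

In this section we define the orbits which we study. We then associate a sequence of graphs with each subvariety meeting such an orbit (see Lemma 4.3).

**Definition 4.1.** A **dense orbit of type $(K,r,d)$** consists of:

- an irreducible closed subvariety $X\subset\mathbb A^r$ with $\dim X\ge2$ and $\deg X\le d$;
- a rational map $f:X\dashrightarrow X$;
- a Zariski dense sequence $(x_n)_{n\ge0}$ in $X\cap K^r$.

We require that, for every $n$, the map $f$ be given by some formula of degree $\le d$ defined at $x_n$, and that $x_{n+1}=f(x_n)$.

Density implies that $f$ is dominant, that the $x_n$ are pairwise distinct, and that every tail of the sequence is a dense orbit of the same type. The iterate $f^k$ is regular at $x_n$, with value $x_{n+k}$.

**Definition 4.2.** Let $Z\subset X$ be an irreducible closed subvariety containing a point of the orbit, and let $k\geq 0$. The **$k$-th graph** $\Gamma_k(Z)\subset\mathbb A^{2r}$ is the closure of the set of pairs $(z,f^k(z))$, where $z$ runs over the points of $Z$ at which $f^k$ is regular.

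This variety is irreducible, of the same dimension as $Z$. It contains $(x_n,x_{n+k})$ whenever $x_n\in Z$.

**Lemma 4.3.**

1. *One has $\deg\Gamma_0(Z)=\deg Z$ and $\deg\Gamma_{k+1}(Z)\le(d+1)^r\deg\Gamma_k(Z)$.*
2. *If $Z\ne X$ and $k\ge1$, then $\Gamma_k(Z)\not\subset\mathbb A^r\times Z$.*

*Proof.* Choose $x_n\in Z$ and a formula $\Phi$ for $f$, of degree $\le d$, defined at $x_{n+k}$. The map $(z,y)\mapsto(z,\Phi(y))$ is a formula of degree $\le d+1$ which sends $\Gamma_k(Z)$ dominantly to $\Gamma_{k+1}(Z)$. So (1) follows from Lemma 2.3.

If the inclusion in (2) held, induction would give $x_{n+lk}\in Z$ for all $l\ge0$. A tail of the orbit would then lie in the second projections of $\Gamma_0(Z),\dots,\Gamma_{k-1}(Z)$. These have dimension less than $\dim X$, which contradicts density. ∎

**Notation 4.4.** Until the end of Section 6, we fix a dense orbit of type $(K,r,d)$, an integer $N\ge1$ and a real number $M$ such that
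$$h(x_n)\le M\qquad\text{for }0\le n<N.$$
We assume that $M$ is larger than a suitable constant $M_0(K,r,d)>d$. The symbol $M^{O(1)}$ denotes a power of $M$ whose exponent depends **only on $r$**. We set
$$\Delta:=(2M)^{12r^2}.$$

**Definition 4.5.** Let $T\geq1$. An irreducible closed subvariety $Z\subset X$ is **$T$-rich** if $\deg Z\le T$ and $x_n\in Z$ for at least $N/T$ indices $n\in[0,N)$.

Thus $X$ is $M$-rich, and a point $x_n$ with $n<N$ is $T$-rich exactly when $N\le T$.

**Lemma 4.6.** *Let $Z$ be $M$-rich and of positive dimension, and let $k\geq0$. Let $A$ be a set of at least $N/(8M^2)$ indices $n$ such that $x_n\in Z$ and $n+k<N$. Assume one of the following:*

1. *the pairs $(x_n,x_{n+k})$, for $n\in A$, lie in a closed subset $Y\subsetneq\Gamma_k(Z)$ of degree $\le M^{O(1)}$;*
2. *$\deg\Gamma_k(Z)\ge\Delta$.*

*Then $Z$ strictly contains an $M^{O(1)}$-rich subvariety.*

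*Proof.* In case (1), some component of $Y$ contains at least $|A|/\deg Y$ of the pairs. The closure of its first projection has dimension less than $\dim Z$ and degree at most $\deg Y$. It is the required subvariety.

In case (2), let $i\le k$ be the first index with $\deg\Gamma_i(Z)\ge\Delta$. As $\deg Z<\Delta$, Lemma 4.3 gives
$$\Delta\le\deg\Gamma_i(Z)\le(d+1)^r\Delta .$$
The pairs $(x_n,x_{n+i})$, for $n\in A$, lie on $\Gamma_i(Z)$ and have height $\le2M$. Apply Proposition 3.1 with $s=2r$ and $H=2M$, followed by Bézout's inequality. This puts us in case (1), with $i$ in place of $k$. ∎

## 5. From a proper subvariety to a smaller one

In this section we use the returns of the orbit to a rich proper subvariety in order to lower its dimension.

**Proposition 5.1.** *Every $M$-rich subvariety $Z\subsetneq X$ of positive dimension strictly contains an $M^{O(1)}$-rich subvariety.*

*Proof.* If $N<4M$, take a point $x_n\in Z$ with $n<N$. Assume therefore that $N\ge4M$.

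List the indices $n<N$ with $x_n\in Z$ in increasing order. There are at least $N/M-1$ gaps between successive ones, and at most $N/(2M)$ of these gaps exceed $2M$. So at least $N/(4M)$ gaps are $\le2M$. Hence there are an integer $k\in[1,2M]$ and a set $A$ of at least $N/(8M^2)$ indices such that
$$x_n\in Z,\qquad x_{n+k}\in Z,\qquad n+k<N\qquad(n\in A).$$

If $\deg\Gamma_k(Z)\ge\Delta$, apply Lemma 4.6(2). Otherwise set
$$Y=\Gamma_k(Z)\cap(\mathbb A^r\times Z).$$
By Lemma 4.3(2), this is a proper subset of $\Gamma_k(Z)$. It has degree $\le\Delta M$ and contains $(x_n,x_{n+k})$ for $n\in A$. Apply Lemma 4.6(1). ∎

## 6. The first proper subvariety

The previous argument does not apply to $X$, which is invariant under $f$. In this section we treat that case. It is the only place where the hypothesis $\dim X\ge2$ is essential.

**Proposition 6.1.** *The variety $X$ strictly contains an $M^{O(1)}$-rich subvariety.*

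*Proof.* We are done in either of two situations:

- (a) $N\le M^{O(1)}$;
- (b) some polynomial of degree $\le M^{O(1)}$, not identically zero on $X$, vanishes at $x_n$ for at least $N/M^{O(1)}$ indices $n<N$.

In the first we take the point $x_0$. In the second we take a suitable component of the hypersurface section. We may assume that $N\ge2$, and we set $L=\lfloor N/2\rfloor$.

• **Reduction to a birational map whose iterates have small degree.** If $\deg\Gamma_k(X)\ge\Delta$ for some $k\le L$, apply Lemma 4.6(2) with $A=[0,L)$. So assume that $\deg\Gamma_k(X)<\Delta$ for all $k\le L$.

By Bézout's inequality, a general fibre of $f^L$ has fewer than $\Delta$ points. If $f$ is not birational, then $2^L<\Delta$ and (a) holds. Assume that $f$ is birational. The graph of $f^{-k}$ is the transpose of that of $f^k$.

By Lemma 2.5, each $f^k$ with $|k|\le L$ is given by a formula of degree $\le E$, for some integer $E\le M^{O(1)}$. In view of (b), we may also assume:

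$(*)$ *A polynomial of degree $\le2E$ which vanishes at more than $L/8$ of the points $x_0,\dots,x_{N-1}$ vanishes on $X$.*

• **The iterates have formulas of small height.** Choose monomials which form a basis of the space of restrictions to $X$ of polynomials of degree $\le E$. Let $V$ be their span. Fix $k$ with $|k|\le L$, and consider the linear system
$$P_i(x_n)=Q(x_n)\,(x_{n+k})_i\qquad(1\le i\le r,\quad n,\,n+k\in[0,N))\tag{6.2}$$
in the unknowns $Q,P_1,\dots,P_r\in V$.

A formula $(Q^0,P^0_1,\dots,P^0_r)$ for $f^k$ with entries in $V$ is a nonzero solution. Indeed, $(x_n,x_{n+k})$ lies on the closure of the graph of $f^k$, whatever the sign of $k$. By Lemma 2.1(3), there is a nonzero solution
$$\Phi_k=(Q_k,P_{k,1},\dots,P_{k,r})$$
with coefficients in $K$ and of height $\le M^{O(1)}$.

The polynomial $Q^0P_{k,i}-Q_kP^0_i$ vanishes at $N-|k|\ge L$ of the points $x_n$. By $(*)$, it vanishes on $X$. If $Q_k$ vanished on $X$, so would every $P_{k,i}$, and the solution would be zero. Therefore $\Phi_k$ is a formula for $f^k$.

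• **Choice of a prime.** Call a pair of integers $(b,n)\in[0,L)^2$ *regular* if
$$Q_{n-b}(x_b)\ne0\quad\text{and}\quad Q_{b-n}(x_n)\ne0.$$
There are fewer than $2L$ possible differences. By $(*)$, each condition fails for at most $2L\cdot L/8$ pairs. So there is an index $b$ such that $(b,n)$ is regular for at least $L/2$ values of $n$. Fix it.

For each such $n$, consider the coordinates of $x_b$ and $x_n$, the coefficients of $\Phi_{n-b}$ and $\Phi_{b-n}$, and the inverses of the two nonzero numbers above. By Lemma 2.1, they are all integral outside a set of at most $M^{O(1)}$ primes. As in Proposition 3.1, we can choose a prime $\mathfrak p_n$ of norm $\le M^{O(1)}$ outside this set.

The pair $(\mathfrak p_n,\ x_n\bmod\mathfrak p_n)$ takes at most $R\le M^{O(1)}$ values. One value occurs at least $L/(2R)$ times. Unless (a) holds, this number is at least $2$. We then obtain indices $n<n'<L$, both forming regular pairs with $b$, such that
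$$\mathfrak p_n=\mathfrak p_{n'}=:\mathfrak p,\qquad x_n\equiv x_{n'}\pmod{\mathfrak p},\qquad k:=n'-n\le4R.$$

• **An invariant residue disc.** Let $\mathcal O$ be the completed local ring at $\mathfrak p$, with uniformizer $\pi$ and residue field of cardinality $q\le M^{O(1)}$. Set
$$F:=\Phi_{n'-b}\circ\Phi_{b-n},\qquad U:=x_n+\pi\mathcal O^r.$$
By (6.2), we have $\Phi_{b-n}(x_n)=x_b$ and $\Phi_{n'-b}(x_b)=x_{n'}$. Both formulas have integral coefficients, and their denominators are units at these points. So $F$ is defined on $U$, where it has an expansion
$$F(x_n+z)=x_{n'}+\sum_{|\alpha|\ge1}c_\alpha z^\alpha,\qquad c_\alpha\in\mathcal O^r.$$
In particular, $F(U)\subset U$.

The restriction of $F$ to $X$ equals $f^k$ as a rational map. If $x_l\in U$, then both maps are regular at $x_l$, so $F(x_l)=x_{l+k}$. By induction,
$$x_{n+lk}=F^l(x_n)\qquad\text{for all }l\ge0.$$
No good reduction of $f$ at the intermediate points of the orbit is needed for this.

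• **Divisibility of finite differences.** Let $\mathcal O\langle t\rangle$ be the ring of power series in $t=(t_1,\dots,t_r)$ whose coefficients lie in $\mathcal O$ and tend to zero. The map
$$G(t):=\pi^{-1}\bigl(F(x_n+\pi t)-x_n\bigr)$$
has coordinates in this ring, and its reduction modulo $\pi$ is affine.

The affine maps over the residue field form a monoid with $q^{r^2+r}$ elements. Hence there is a positive integer $a\le q^{r^2+r}$ such that $G^{2a}\equiv G^a\pmod\pi$, coefficient by coefficient. Define an $\mathcal O$-linear operator $\tau$ on $\mathcal O\langle t\rangle$ by $\tau\varphi=\varphi\circ G^a$. The image of $\tau(\tau-1)$ lies in $\pi\mathcal O\langle t\rangle$. Therefore
$$\tau^i(\tau-1)^i\,\mathcal O\langle t\rangle\subset\pi^i\mathcal O\langle t\rangle\qquad(i\ge0).\tag{6.3}$$

• **Construction of the hypersurface.** Choose two coordinates which are algebraically independent on $X$. Set $e=\lceil M^2\rceil$ and $D=\binom{e+2}2$. Let $v(z)$ be the vector of the $D$ monomials of degree $\le e$ in these two coordinates. Put
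$$\varphi(t)=v(x_n+\pi t),\qquad y_l=x_{n+lak}.$$
Then $v(y_l)=(\tau^l\varphi)(0)$. For $l\ge D$, the binomial formula gives
$$v(y_l)=\sum_{i\ge0}\binom{l-D}{i}w_i,\qquad w_i:=\bigl(\tau^D(\tau-1)^i\varphi\bigr)(0).$$
By (6.3), $w_i\in\pi^{\min(i,D)}\mathcal O^D$.

Consider the indices $l\ge D$ with $n+lak<N$. By Lemma 2.4, the determinant of any $D$ of the corresponding vectors $v(y_l)$ has order at least $D(D-1)/2$. If it is nonzero, Lemma 2.1 gives
$$\frac{D-1}2\le\kappa(eM+\log D).$$
Since $D-1\ge eM^2/2$, this fails for $M\ge M_0$.

So a nonzero polynomial of degree $\le e$ in the two chosen coordinates vanishes at all these points $y_l$. It does not vanish identically on $X$. As $n<N/2$, there are at least $N/(2ak)-D$ such points. Finally $akD\le M^{O(1)}$, so either (a) or (b) holds. ∎

**Remark 6.4.** The use of powers of $\tau-1$ comes from Poonen's proof [Po 14] of the $p$-adic interpolation of iterates, which simplifies the constructions of [BGT 10]. The additional factor $\tau^i$ in (6.3) lets us dispense with invertibility of the reduction of $G$.

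## 7. The polynomial lower bound

In this section we combine the two descent statements. We first obtain a uniform estimate, and then the theorem stated in the title.

**Theorem 7.1.** *There exist constants $C=C(r)$ and $M_0=M_0(K,r,d)$ with the following property. If $M\ge M_0$, and if $N$ consecutive points of a dense orbit of type $(K,r,d)$ have height at most $M$, then $N\le M^C$.*

*Proof.* Passing to a tail, we may assume that the points are $x_0,\dots,x_{N-1}$. Let $C_1=C_1(r)\ge1$ be an exponent valid in both Propositions 5.1 and 6.1.

By Proposition 6.1, there is an $M^{C_1}$-rich subvariety $Z_1\subsetneq X$. If it is not a point, apply Proposition 5.1 with $M^{C_1}$ in place of $M$, and continue in this way. The dimension drops at each step. After at most $r$ steps we reach a point which is $M^{C}$-rich, where $C=C_1^r$. The $x_n$ are pairwise distinct, so $N\le M^C$. ∎

We say that an orbit is **well defined** if the map is regular at each of its points.

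**Theorem 7.2.** *For every $r$ there exists $c>0$ with the following property. Let $X\subset\mathbb P^r$ be an irreducible quasi-projective variety over $\overline{\mathbb Q}$, of dimension at least two. Let $f:X\dashrightarrow X$ be a rational map, and let $(x_n)$ be a well defined, Zariski dense orbit in $X(\overline{\mathbb Q})$. Then there exists $N_0$ such that*
$$\max_{n_0\le n<n_0+N}h(x_n)\ge N^c\qquad\text{for all }n_0\ge0\text{ and }N\ge N_0.$$

*Proof.* The data $X,f,x_0$ are defined over a number field $K_0$, so the orbit lies in $\mathbb P^r(K_0)$. Choose $\theta$ of degree $r+1$ over $K_0$ and set $K=K_0(\theta)$. The hyperplane $\sum_{i=0}^r\theta^iz_i=0$ has no $K_0$-point. Its complement is an affine space containing the orbit, and the affine height differs from $h$ by a bounded amount.

Replace $X$ by the part of its closure lying in this affine space. The open set where $f$ is regular with affine values is covered by the domains of finitely many formulas. We thus have a dense orbit of type $(K,r,d)$ for some $d$. Theorem 7.1 gives the result with $c=1/(2C)$. ∎

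**Example 7.3.** The orbit $(n,2^n)$ of $(t,z)\mapsto(t+1,2z)$ is dense in the plane and has height $n\log 2$. So $c$ cannot exceed $1$. The orbit $x_n=n$ on the line shows that the hypothesis on the dimension is necessary.

## 8. Difference equations and arithmetic degrees

In this section we apply Theorem 7.2 to equations whose coefficients depend rationally on time. We identify the solutions which escape the polynomial bound (see Proposition 8.2), and then compute arithmetic degrees (see Theorem 8.4).

**Definition 8.1.** A sequence $(z_n)$ in $\mathbb P^s(\overline{\mathbb Q})$ is **quasi-rational** if there are $q\ge1$ and $R_0,\dots,R_{q-1}\in\mathbb P^s(\overline{\mathbb Q}(t))$ such that $z_n=R_i(n)$ for all large $n\equiv i\pmod q$.

**Proposition 8.2.** *Let $f$ be a rational self-map of $\mathbb A^1\times\mathbb P^s$ with first component $t+1$. Let $x_n=(t_0+n,z_n)$ be a well defined orbit over $\overline{\mathbb Q}$. Then either $(z_n)$ is quasi-rational, or*
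$$\max_{n<N}h(z_n)\ge N^{c}$$
*for all large $N$, where $c>0$ depends only on $s$.*

*Proof.* The closures of the tails of the orbit stabilize. After discarding finitely many terms, assume that they all equal $X$.

Each irreducible component of $X$ meets the orbit, so $f$ is defined at its generic point. The images of these components are together dense in $X$. Hence $f$ permutes the components, mapping each one dominantly to another. A single orbit is dense, so this permutation is a cycle. We may number the components $X_0,\dots,X_{q-1}$ so that $x_n\in X_{n\bmod q}$. Then $(x_{i+lq})_l$ is a dense orbit of $f^q$ on $X_i$.

• **Some $X_i$ has dimension at least two.** Apply Theorem 7.2 in the Segre embedding. Since $h(t_0+n)=O(\log n)$, we obtain the lower bound after decreasing the exponent.

• **All the $X_i$ are curves.** On the smooth projective model of $X_i$, the function $t$ is nonconstant and satisfies $t\circ f^q=t+q$. Comparing degrees shows that $f^q$ is an automorphism. The finite set of branch values of $t$ is therefore stable under translation by $q$, so it is contained in $\{\infty\}$. By the Riemann–Hurwitz formula, $t$ has degree one. Thus $z$ is a rational function of $t$ on each $X_i$, and $(z_n)$ is quasi-rational. ∎

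**Corollary 8.3.** *Let $(a_n)$ be a sequence of algebraic numbers satisfying*
$$a_{n+s}=R(n,a_n,\dots,a_{n+s-1}),$$
*where $R$ is a rational function over $\overline{\mathbb Q}$ whose denominator does not vanish at these points. Then either $(a_n)$ is quasi-rational, or $\max_{n<N}h(a_n)\ge N^{c}$ for all large $N$, with $c=c(s)>0$.*

*Proof.* Apply Proposition 8.2 to $z_n=[1:a_n:\dots:a_{n+s-1}]$, and decrease the exponent. ∎

Kawaguchi and Silverman [KS 16] conjectured that, for a well defined dense orbit of a dominant rational map, the **arithmetic degree**
$$\alpha_f(x_0)=\lim_{n\to\infty}\max\{1,h(x_n)\}^{1/n}$$
exists and equals the first dynamical degree $\lambda_1(f)=\lim_n(\deg f^n)^{1/n}$.

**Theorem 8.4.** *Let $F_t$ be an endomorphism of $\mathbb P^s$ over $\overline{\mathbb Q}(t)$, given by forms of degree $\delta\ge2$, where $s\ge1$. Set $f(t,z)=(t+1,F_t(z))$. For every well defined orbit $x_n=(t_0+n,z_n)$ over $\overline{\mathbb Q}$, there is a real number $\widehat h\ge0$ such that*
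$$h(z_n)=\widehat h\,\delta^n+O(\log n).$$
*Moreover, $\widehat h=0$ if and only if $(z_n)$ is quasi-rational. In particular, the Kawaguchi–Silverman conjecture holds for $f$.*

*Proof.* We use the usual estimate in families (compare [CS 93]). By the Nullstellensatz over $\overline{\mathbb Q}(t)$, a power of each homogeneous coordinate lies in the ideal generated by the forms defining $F_t$. Specializing these identities gives
$$|h(F_t(z))-\delta h(z)|\le C'(h(t)+1)$$
for all $z$ and all $t$ outside a finite set. Hence
$$h(z_{n+1})=\delta h(z_n)+O(\log n).$$
By telescoping, the limit $\widehat h=\lim\delta^{-n}h(z_n)$ exists and the stated estimate holds.

If $\widehat h=0$, then $h(z_n)=O(\log n)$, and Proposition 8.2 shows that $(z_n)$ is quasi-rational. Conversely, a quasi-rational sequence has height $O(\log n)$, which forces $\widehat h=0$.

The second component of $f^n$ has degree $\delta^n$ in $z$ and degree $O(\delta^n)$ in $t$. So $\lambda_1(f)=\delta$. If $(z_n)$ is quasi-rational, the orbit lies on finitely many curves. A dense orbit therefore has $\widehat h>0$, and its arithmetic degree is $\delta$. ∎

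**Remark 8.5.** For $s=1$, Halburd [Ha 05] considered *admissible* solutions, whose heights dominate those of the coefficients, and showed that their heights cannot grow polynomially when $\delta\ge2$. The new part of Theorem 8.4 is the description of the case $\widehat h=0$. This case occurs: $a_n=n$ solves $a_{n+1}=a_n^2-n^2+n+1$.

## References

[BGS 21] J. P. Bell, D. Ghioca, M. Satriano, *Dynamical uniform bounds for fibers and a gap conjecture.* Int. Math. Res. Not. (2021).

[BGT 10] J. P. Bell, D. Ghioca, T. J. Tucker, *The dynamical Mordell–Lang problem for étale maps.* Amer. J. Math. 132 (2010).

[BHS 20] J. P. Bell, F. Hu, M. Satriano, *Height gap conjectures, D-finiteness, and a weak dynamical Mordell–Lang conjecture.* Math. Ann. 378 (2020).

[BNZ 20] J. P. Bell, K. D. Nguyen, U. Zannier, *D-finiteness, rationality, and height.* Trans. Amer. Math. Soc. 373 (2020).

[BP 89] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals.* Duke Math. J. 59 (1989).

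[CCDN 20] W. Castryck, R. Cluckers, P. Dittmann, K. H. Nguyen, *The dimension growth conjecture, polynomial in the degree and without logarithmic factors.* Algebra Number Theory 14 (2020).

[CS 93] G. S. Call, J. H. Silverman, *Canonical heights on varieties with morphisms.* Compositio Math. 89 (1993).

[ELV 23] J. S. Ellenberg, B. Lawrence, A. Venkatesh, *Sparsity of integral points on moduli spaces of varieties.* Int. Math. Res. Not. (2023).

[Ha 05] R. G. Halburd, *Diophantine integrability.* J. Phys. A 38 (2005).

[HB 02] D. R. Heath-Brown, *The density of rational points on curves and surfaces.* Ann. of Math. 155 (2002).

[He 83] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields.* Theoret. Comput. Sci. 24 (1983).

[KS 16] S. Kawaguchi, J. H. Silverman, *On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties.* J. Reine Angew. Math. 713 (2016).

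[MW 24] Y. Matsuzawa, L. Wang, *Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps.* Trans. Amer. Math. Soc. 377 (2024).

[Po 14] B. Poonen, *p-adic interpolation of iterates.* Bull. Lond. Math. Soc. 46 (2014).
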